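\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\proc}[1]{\textup{\textsf{#1}}}

\title{Optimal Spectral and Cut Release of Graphs\\ under Pure Differential Privacy in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

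\begin{abstract}
We show that the Laplacian of any nonnegative weighted $n$-vertex graph $G$ can be approximated under \emph{pure} $\eps$-edge differential privacy in polynomial time. The output is a nonnegative weighted graph $H$ such that, with probability at least $1-\beta$, for all $\gamma\in(0,1]$ at once,
\[
 (1-\gamma)L_G-\frac{\tau}{\gamma}I\preceq L_H\preceq(1+\gamma)L_G+\frac{\tau}{\gamma}I,
 \qquad \tau=O\Bigl(\frac{\log(n/\beta)}{\eps}\Bigr).
\]
Each cut $(S,V\setminus S)$ is therefore preserved with relative error $\gamma$ and additive error $\tau|S|/\gamma$. The best previous efficient algorithm needs $\delta>0$ and a fixed $\gamma$, covers only cuts, and has additive error $O(n\log n/(\gamma\eps))$ however small $S$ is.

Under $(\eps,\delta)$-privacy with $\delta\ge n^{-O(1)}$, the factor $\log n$ improves to $\sqrt{\log n\cdot\log(e+\eps/\delta)}$. We prove a matching lower bound. This determines the optimal error up to constants for all $0\le\delta\le\eps/\log n$ and $n^{-0.49}\le\gamma\le1/200$.

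The algorithm replaces the regularized SDP of earlier work by a log-concave distribution over its dual variables, and obtains relative error by averaging over many contractions of the graph.
\end{abstract}

\section{Introduction}

The edges of a social, financial or communication network are often confidential, while its large-scale structure is what analysts want to study. Differential privacy~\cite{DMNS06} makes this distinction precise. A randomized algorithm $\mathcal M$ is $(\eps,\delta)$-differentially private (DP) if
\[
 \Pr[\mathcal M(w)\in O]\le e^{\eps}\Pr[\mathcal M(w')\in O]+\delta
\]
for all events $O$ and all adjacent inputs $w,w'$. The guarantee is \emph{pure} if $\delta=0$. We work with edge privacy: the vertex set $V=[n]$ is public, and two vectors of edge weights are adjacent if $\norm{w-w'}_1\le1$.

A much studied task in this model is to publish a graph $H$ whose cuts resemble those of the private graph $G$. Writing $w_G(S)$ for the weight of the cut $(S,V\setminus S)$, one asks that
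\begin{equation}\label{eq:cut}
 |w_H(S)-w_G(S)|\le\gamma\,w_G(S)+\alpha\qquad\text{for all }S\subseteq V.
\end{equation}
For $\gamma=0$ and constant $\eps$, the best $\alpha$ is about $n^{3/2}$ in the worst case and about $\sqrt{mn}$ for graphs with $m$ edges~\cite{GRU12,EKKL20,LUZ24}. For constant $\gamma>0$, the exponential mechanism over cut sparsifiers achieves $\alpha=O(n\log n/\eps)$ with pure privacy, but it takes exponential time~\cite{BBDS12,EKKL20}.

Efficient algorithms have approached this benchmark only recently. Aamand et al.~\cite{ACD25} reached $\alpha=n^{5/4+o(1)}$ by a private expander decomposition, and Fan et al.~\cite{FLP26} lowered this to $n^{13/12+o(1)}$. Eli\'a\v s et al.~\cite{EKK26} then obtained $\alpha=O\bigl(\frac{n}{\gamma\eps}\log^7\frac{n}{\gamma\eps\delta\beta}\bigr)$, where $\beta$ is the failure probability. Liu and Meng~\cite{LM26} reduced the seven logarithms to one when $\gamma,\eps,\delta,\beta$ are at least inverse polynomial in $n$. They also showed that one logarithm is necessary when $\delta\le\eps/n^2$.

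These algorithms share two limitations. First, they all require $\delta>0$. Under pure privacy we know of no efficient bound on $\alpha$ below $n^{3/2}$, and even for Max-Cut the recent algorithm of Chen, Narayanan Sridharan and Steurer~\cite{CSS26} assumes low threshold rank. Second, an additive error of $n\log n$ hides every small set in a sparse graph and does not control the spectrum. The private spectral approximations that we know of~\cite{BBDS12,LUZ24,FLP26} have worst-case additive error polynomial in $n$.

We remove both limitations, with an error that is optimal up to a constant factor.

\subsection{Our Results}

Let $L_G$ be the Laplacian of $G$, and define
\[
 \tau_*=\frac1\eps\sqrt{\log\frac n\beta\cdot\min\Bigl\{\log\frac n\beta,\ \log\Bigl(e+\frac\eps\delta\Bigr)\Bigr\}}.
\]
In particular, $\tau_*=\log(n/\beta)/\eps$ when $\delta=0$.

\begin{theorem}\label{thm:main}
Let $n\ge2$, $0<\eps\le1$, $0\le\delta<1$ and $0<\beta<1/10$. There is an $(\eps,\delta)$-edge-DP algorithm with running time polynomial in $n$, $\log(1/\eps)$ and $\log(1/\beta)$ that maps every nonnegative weighted $n$-vertex graph $G$ to a nonnegative weighted graph $H$ such that, with probability at least $1-\beta$,
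\[
 |x^\top(L_H-L_G)x|\le C\Bigl(\sqrt{\tau_*\cdot x^\top L_Gx}\;\norm x+\tau_*\norm x^2\Bigr)
 \qquad\text{for all }x\in\R^n.
\]
Here $C$ is an absolute constant.
\end{theorem}

As in~\cite{EKK26}, time is measured on a real RAM with elementary functions and exact sampling from standard distributions. The algorithm has no parameter $\gamma$. The AM--GM inequality and the choice $x=\mathbf 1_S$ give the following consequences.

\begin{corollary}\label{cor:main}
On the event of Theorem~\ref{thm:main}, for all $\gamma\in(0,1]$ and all $S\subseteq V$,
\begin{gather*}
 (1-\gamma)L_G-O(\tau_*/\gamma)I\preceq L_H\preceq(1+\gamma)L_G+O(\tau_*/\gamma)I,\\
 |w_H(S)-w_G(S)|\le\gamma\,w_G(S)+O\bigl(\tau_*\min\{|S|,n-|S|\}/\gamma\bigr).
\end{gather*}
Moreover, $\norm{L_H-L_G}=O(\sqrt{\tau_*d}+\tau_*)$ if $G$ has maximum weighted degree $d$.
\end{corollary}

The next theorem shows that $\tau_*$ cannot be improved, even for the weaker guarantee~\eqref{eq:cut} and even with unlimited running time.

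\begin{theorem}\label{thm:lower}
Fix $\kappa\in(0,1/2)$ and let $n$ be sufficiently large. Let $n^{-1/2+\kappa}\le\gamma\le1/200$, $0<\eps\le1$ and $0\le\delta\le\eps/\log n$. If an $(\eps,\delta)$-edge-DP algorithm satisfies~\eqref{eq:cut} with probability at least $39/40$ on every input, then
\[
 \alpha=\Omega_\kappa\Bigl(\frac{n}{\gamma\eps}\sqrt{\log n\cdot\min\{\log n,\log(\eps/\delta)\}}\Bigr).
\]
\end{theorem}

For $\delta\le n^{-\Omega(1)}$ this lower bound is due to Liu and Meng~\cite{LM26}. For larger $\delta$, their upper bound has the factor $\log n$ and their lower bound has the factor $\log(\eps/\delta)$. Theorems~\ref{thm:main} and~\ref{thm:lower} show that the truth is the geometric mean of the two. Table~\ref{tab:compare} compares the upper bounds.

We do not claim tightness outside the range of Theorem~\ref{thm:lower}. In particular, a gap of at most a logarithmic factor remains for $\gamma=n^{-1/2+o(1)}$. The polynomial in our running time is large, and we have not tried to reduce it.

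\begin{table}[t]
\centering
\caption{Additive error on the cut $(S,V\setminus S)$ for constant $\gamma,\eps$ and inverse-polynomial $\beta$ and, where needed, $\delta$.}
\label{tab:compare}
\begin{tabular}{@{}lllll@{}}
\toprule
Result & Privacy & Running time & Approximates & Additive error\\
\midrule
\cite{GRU12} & pure & polynomial & cuts & $O(n^{3/2})$\\
\cite{BBDS12,EKKL20} & pure & exponential & cuts & $O(n\log n)$\\
\cite{ACD25} & approximate & polynomial & cuts & $n^{5/4+o(1)}$\\
\cite{FLP26} & approximate & polynomial & cuts & $n^{13/12+o(1)}$\\
\cite{EKK26} & approximate & polynomial & cuts & $O(n\log^7n)$\\
\cite{LM26} & approximate & polynomial & cuts & $O(n\log n)$\\
\textbf{This work} & pure & polynomial & all quadratic forms & $O(|S|\log n)$\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Applications.}
Any computation on $H$ is post-processing. By Corollary~\ref{cor:main} with a small constant $\gamma$, running the Goemans--Williamson algorithm~\cite{GW95} on $H$ gives a cut of $G$ of weight at least $0.878\,\mathrm{OPT}-O(n\log n/\eps)$. This holds for every weighted graph, under pure privacy.

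Since the error scales with $|S|$, sparsest cut no longer needs a balance constraint. Let $\phi_G(S)=w_G(S)/\min\{|S|,n-|S|\}$. With $\gamma=1/2$ we have $|\phi_H(S)-\phi_G(S)|\le\phi_G(S)/2+O(\log n/\eps)$ for every $S$. A nonprivate $\rho$-approximation run on $H$ therefore returns a set of expansion at most $3\rho\min_S\phi_G(S)+O(\rho\log n/\eps)$ in $G$.

\subsection{Technical Overview}

\subsubsection{The Algorithm}

\paragraph{A witness from a random diagonal.}
Let $D$ be the rescaled difference between a private adjacency matrix and a public candidate. The dual of the Max-Cut SDP looks for a vector $y$ of small sum with $\diag(y)\succeq D$. We do not solve this program. We draw $y$ from a log-concave density that favors small sums and keeps the diagonal of $R=(\diag(y)-D)^{-1}$ below one. We keep $y$ hidden and release $z=Rg$, where $g$ has independent coordinates. Integration by parts shows that
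\begin{equation}\label{eq:intro-cert}
 D\preceq\diag\bigl(12+11\,\E[z_u(Dz)_u]\bigr)_u .
\end{equation}
The $u$th entry on the right is controlled by the regret of multiplicative weights on the edges at $u$ alone. So a regret bound at each vertex gives a spectral bound. On graphs of degree $d$, this yields error $O(\sqrt{\tau_*d})$ in operator norm.

\paragraph{From additive to relative error.}
The bound $\sqrt{\tau_*d}$ is too large for vectors $x$ that vary little along edges. For these we contract the graph. Suppose $\Pi$ moves each vertex to a random nearby vertex of a small set. The adjacency matrix $B$ satisfies
\[
 x^\top Bx=(x-\Pi x)^\top B(x+\Pi x)+x^\top(\Pi^\top B\Pi)x.
\]
The vector $x-\Pi x$ is controlled by the energy $x^\top L_Bx$, so the additive learner can handle the first term. The second term is the same problem on a smaller graph.

\subsubsection{The Analysis: Main Challenges}

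\paragraph{Pure privacy at the rate of advanced composition.}
Multiplicative weights needs about $\log n/\gamma^2$ witnesses, and basic composition would lose a factor $1/\gamma$. Zou~\cite{Zou26} showed how to avoid this loss when the log-likelihood of every transcript has curvature bounded below: a sparse perturbation of the input then gives pure privacy. We do not know such a bound for a Gaussian sample from an SDP optimizer, since the optimizer depends on all edges in a complicated way. Our hidden vector $y$ absorbs this dependence. The slope and curvature of the log-likelihood in the weight of $uv$ are bounded in terms of the public values $|z_u|$ and $|z_v|$.

\paragraph{Contracting without losing a logarithm.}
A single contraction would have to be good for all $x$ at once, which resembles a Kadison--Singer problem. Instead we split the vertices into $s$ parts, contract onto each part, and average the $s$ estimates. The average is good for all $x$ by an edge-counting argument. Using $s$ contractions raises the noise scale by a factor $s^{3/4}$, while each contracted graph can tolerate a factor $s$. The errors along the recursion therefore decay geometrically.

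\subsubsection{Comparison to Prior Work}

Private multiplicative weights is due to Hardt and Rothblum~\cite{HR10}. Driving it by random vectors derived from the Max-Cut SDP is the idea of~\cite{EKKL20}, which is developed further in~\cite{FLP26,EKK26,LM26}. Our witness differs from theirs. Its barrier resembles that of~\cite{BSS12}, and its density is computed by a change of variables as in objective perturbation~\cite{CMS11}. Releasing heavy edges first follows~\cite{EKK26}, and sorting edges into degree classes follows~\cite{LM26}.

Lemma~\ref{lem:convert}(b) is a variant of Zou's input smoothing~\cite{Zou26}, which in turn made a construction of Fitzsimons~\cite{Fit26} efficient. Our variant lets the curvature bound depend on the transcript. Halving a ridge term to bootstrap a spectral approximation is a standard device~\cite{KLM14}. Our partition is a weighted form of the domatic partitions of~\cite{FHKS02}. The lower bound combines the discrepancy arguments of~\cite{EKKL20,LM26} with fingerprinting~\cite{BUV14,SU16,BSU17}.

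\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:alg} describes the algorithm. Sections~\ref{sec:privacy} and~\ref{sec:utility} analyze privacy and utility, and the latter ends with the proof of Theorem~\ref{thm:main}. The appendices prove the coarsening lemma and Theorem~\ref{thm:lower}.

\section{Preliminaries}\label{sec:prelim}

The letters $C,C'$ denote absolute constants that may change between occurrences. Throughout, $\Lambda$ is a sufficiently large constant multiple of $\log(n/\beta)$, and $K_0$ is a sufficiently large absolute constant.

We write $\norm x$ for the Euclidean norm, $x_T$ for the restriction of $x$ to $T$, and $\norm x_\Delta^2=\sum_u\Delta_ux_u^2$. For a matrix, $\norm M_1$ is the sum of the absolute values of its entries. The notation $\pm M\preceq P$ means $-P\preceq M\preceq P$.

We identify a graph with its adjacency matrix. For symmetric $A$, let $\deg_A=A\mathbf 1$ and $L_A=\diag(\deg_A)-A$, so that $x^\top L_Ax=\frac12\sum_{u,v}A_{uv}(x_u-x_v)^2$. If the entries of $A$ lie in $[0,t]$, then $L_A\preceq2\diag(\deg_A)$ and $L_A\preceq ntI$.

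We use the Laplace mechanism, post-processing, basic composition and group privacy~\cite{DR14}, together with the following facts.
\begin{enumerate}
\item[(F1)] Marginals of log-concave functions are log-concave~\cite{Pre73}.
\item[(F2)] If martingale differences are bounded by $C$ and their conditional variances sum to at most $C\Lambda$, then their sum exceeds $C'\Lambda$ with probability at most $e^{-\Lambda}$~\cite{Fre75}.
\item[(F3)] The empirical distribution function of $k$ independent uniform points of $[0,1)$ is uniformly within $\theta$ of the identity, except with probability $2e^{-2\theta^2k}$~\cite{Mas90}.
\item[(F4)] Let finitely many bad events be determined by independent variables. Suppose each event $\mathcal B$ has a weight $\omega_{\mathcal B}\in(0,1)$ with $\Pr[\mathcal B]\le\omega_{\mathcal B}\prod_{\mathcal B'}(1-\omega_{\mathcal B'})$, where the product is over the other events sharing a variable with $\mathcal B$. Then resampling avoids all bad events after at most $\sum_{\mathcal B}\omega_{\mathcal B}/(1-\omega_{\mathcal B})$ steps in expectation~\cite{MT10}.
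\item[(F5)] Let a log-concave density on $\R^m$, computable up to normalization, have covariance between $I/t$ and $tI$. Given a start whose density ratio to the target is at most $e^t$, one can sample within total variation $\mu$ in time $\mathrm{poly}(m,t,\log(1/\mu))$~\cite{LV06,LV07}.
\end{enumerate}

\section{The Algorithm}\label{sec:alg}

The algorithm has four layers. \proc{SpectralRelease} repeatedly improves a public upper bound on the Laplacian by calling \proc{Refine}. \proc{Refine} recurses on contracted graphs and leaves the remaining terms to \proc{Cross}. \proc{Cross} calls the multiplicative-weights routine \proc{LearnBlock}, which draws its updates from \proc{Witness}. Section~\ref{sec:wrap} adds the pre- and post-processing.

To \emph{measure} a vector at scale $\tau$ is to release it with independent $N(0,\tau^2/(64\Lambda))$ noise in each coordinate. For a symmetric matrix the noise is symmetric. Each coordinate is then correct to within $\tau/4$, except with probability $e^{-\Lambda}$. An object is \emph{public} if it is computed from earlier releases. All procedures accept arbitrary real inputs; assumptions such as nonnegativity are used only for utility. Calls on empty vertex sets are skipped.

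\subsection{SpectralRelease: The Main Procedure}

The call $\proc{Refine}(A,P,\tau,\mathcal S)$ takes a private symmetric matrix $A$ on at most $n$ vertices, a public matrix $P\succeq0$, and a finite set $\mathcal S$ of numbers. The elements of $\mathcal S$ are at least $K_0\tau$, and any two differ by a factor of at least two. The call returns a symmetric matrix $\hat A_\lambda$ for each $\lambda\in\mathcal S$. Lemma~\ref{lem:refine} will show that if $A$ is entrywise nonnegative and $L_A\preceq P$, then
\begin{equation}\label{eq:refine}
 \pm(\hat A_\lambda-A)\preceq C_1\sqrt{\tau/\lambda}\,(P+\lambda I)
\end{equation}
for an absolute constant $C_1$. The main procedure has public parameters $\tau$ and $\omega$, and is meant for edge weights in $[0,\omega]$.

\begin{algo}[$\proc{SpectralRelease}(A)$]\label{alg:main}\leavevmode
\begin{enumerate}
\item Let $K_1=\max\{K_0,36(C_1+1)^2\}$ and $\lambda_r=2^rK_1\tau$. Let $r_*\ge0$ be minimal with $\lambda_{r_*}\ge n\omega$, and put $P_{r_*}=\lambda_{r_*}I$. Measure $\deg_A$ at scale $\tau$, obtaining $\tilde d$.
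\item For $r=r_*-1,\dots,0$, let $\hat A=\proc{Refine}(A,P_{r+1},2^r\tau,\{\lambda_r\})$ and
\[
 P_r=\diag(\tilde d)-\hat A+\tfrac16(P_{r+1}+\lambda_rI).
\]
If this matrix is not positive semidefinite, replace it by $0$.
\item Call $\proc{Refine}(A,P_0,\tau,\{\lambda_0,\dots,\lambda_{r_*}\})$ and put $\hat L_r=\diag(\tilde d)-\hat A_{\lambda_r}$.
\item Find a graph $h$ with weights in $[0,\omega+\tau]$ such that, for all $r$,
\[
 \pm(L_h-\hat L_r)\preceq(C_1+2)\sqrt{\tau/\lambda_r}\,(P_0+\lambda_rI).
\]
Round its weights down to multiples of $\tau/n$ and return it.
\end{enumerate}
\end{algo}

Here and below, ``find a graph'' means the following. We run the ellipsoid method for long enough to succeed whenever the feasible region contains a cube of side $\tau/(2n)$. If it fails, we use the empty graph.

\subsection{Refine: Recursion on Contracted Graphs}

\subsubsection{Degree classes and coarsening}

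Let $q$ be a public graph on $V$ with weights in $[0,\tau]$. Put $\Delta=\deg_q+\tau\mathbf 1$, and for $j\ge0$ put
\[
 d_j=2^j\tau,\qquad U_j=\{u:d_j\le\Delta_u<2d_j\},\qquad E_j(x)=\sum_{u\in U_j}\sum_{v\in V}q_{uv}(x_u-x_v)^2 .
\]
The classes $U_j$ partition $V$, and $\sum_jE_j(x)=2x^\top L_qx$. The next lemma, proved in Appendix~\ref{app:coarsen}, moves most vertices of a class to nearby vertices with prescribed labels.

\begin{lemma}[Coarsening]\label{lem:coarsen}
Let $2^j\ge K_0$. In expected polynomial time one can compute from $q$ an exceptional set $X_j\subseteq U_j$ and labels $\ell:U_j\to[0,1)$ with the following property. For every interval $J\subseteq[0,1)$ with $|J|\ge2^{-j/20}$ and every $u\in U_j\setminus X_j$, there is an efficiently computable probability vector $Q_u^J$ supported on $\{v\in U_j:\ell(v)\in J\}$. For every $x\in\R^V$ and every family $\mathcal J$ of disjoint such intervals,
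\begin{gather}
 \norm{x_{X_j}}^2\le8\bigl(2^{-j/2}\norm x^2+E_j(x)/d_j\bigr),\label{eq:exc}\\
 \sum_{J\in\mathcal J}|J|\sum_{u\in U_j\setminus X_j}\sum_vQ_u^J(v)(x_u-x_v)^2\le64E_j(x)/d_j.\label{eq:move}
\end{gather}
\end{lemma}

\subsubsection{The recursion}

\begin{algo}[$\proc{Refine}(A,P,\tau,\mathcal S)$]\leavevmode
\begin{enumerate}
\item Measure $A$ at scale $\tau$, obtaining $\tilde A$, and let $Y=(\tilde A-\tau/4)_+$ entrywise. Let $B$ be the private matrix $A-Y$ with its diagonal set to zero.
\item Measure $\deg_B$ at scale $\tau$, obtaining $\tilde d$. Find a graph $q$ with weights in $[0,\tau]$ such that $\deg_q\ge\tilde d-\frac\tau2\mathbf 1$ and $L_q\preceq P+\tau I$. Apply Lemma~\ref{lem:coarsen} to its classes.
\item Call $\proc{Cross}(B)$, which returns a matrix $\hat B_\lambda$ for each $\lambda\in\mathcal S$.
\item For each $\lambda\in\mathcal S$, put $\hat A_\lambda=Y$ if $\lambda\ge n^2\tau$. Otherwise let $s=\lfloor(\lambda/\tau)^{1/20}\rfloor$ and do the following.
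\begin{enumerate}
\item For $k\in[s]$, define $\Pi_k\in\R^{V\times V}$ by giving each $u\in U_j$ the row
\[
 \Pi_k(u,\cdot)=\begin{cases}
 Q_u^{[(k-1)/s,\,k/s)}&\text{if }d_j\ge\lambda\text{ and }u\notin X_j,\\
 e_u&\text{if }d_j\ge s\lambda\text{ and }u\in X_j,\\
 0&\text{otherwise.}
 \end{cases}
\]
Let $V_k$ index the nonzero columns of $\Pi_k$, and let $A_k$ be the restriction of $\Pi_k^\top B\Pi_k$ to $V_k$.
\item For $\xi\in\R^{V_k}$ put $\cV_k(x,\xi)=\sum_{u,v}\Delta_u\Pi_k(u,v)(x_u-\xi_v)^2$. Define the public matrix $P_k'\succeq0$ by
\[
 \xi^\top P_k'\xi=3\min_x\{x^\top Px+\cV_k(x,\xi)\}.
\]
\item Let $\hat A^{(k)}=\proc{Refine}(A_k,P_k',s^{3/4}\tau,\{s\lambda\})$, padded with zeros. Let $\hat A_\lambda$ be the symmetric part of
\[
 Y+\frac1s\sum_{k=1}^s\Bigl(\hat A^{(k)}+(I-\Pi_k)^\top\hat B_\lambda(I+\Pi_k)\Bigr).
\]
\end{enumerate}
\end{enumerate}
\end{algo}

Each recursive call multiplies the ratio $\lambda/\tau$ by $s^{1/4}$, and this ratio is below $n^{2+1/40}$ in every recursive call. So the product of the branching factors $s$ along a path is at most $n^9$, and each $\lambda\in\mathcal S$ causes $O(n^9)$ calls.

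\subsubsection{The cross terms}

Let $U_{\ge i}=\bigcup_{j\ge i}U_j$, and let $B_i$ be the $U_i\times U_{\ge i}$ submatrix of $B$. Denote its column sums by $c_i(v)$. We let such submatrices act on $x\in\R^V$ by restriction. If $f^{>i}$ denotes $f$ with its coordinates outside $U_{\ge i+1}$ set to zero, then
\begin{equation}\label{eq:split}
 f^\top Bx=\sum_if_{U_i}^\top B_ix+\sum_ix_{U_i}^\top B_if^{>i}.
\end{equation}
A vertex of large degree is a column of many blocks $B_i$. To avoid paying for it in each of them, we contract it in the blocks where its column sum is small. For this we use the disjoint intervals $J_k=[\frac1{k+2},\frac1{k+1})$. They satisfy $|J_k|\ge(k+2)^{-2}\ge2^{-j/20}$ whenever $0\le k\le j$ and $2^j\ge K_0$.

\begin{algo}[$\proc{Cross}(B)$]\leavevmode
\begin{enumerate}
\item For each $i$, let $F_i=\proc{LearnBlock}(B_i,d_i)$.
\item For each $i$ with $2^i\ge K_0$, measure $c_i$ at scale $\tau$. Call $v\in U_j$, $j\ge i$, \emph{moved} if $v\notin X_j$ and the measured value of $c_i(v)$ is at most $2d_i$. Let $Q_i$ be the stochastic matrix on $U_{\ge i}$ whose row $v$ is $Q_v^{J_{j-i}}$ if $v$ is moved and $e_v$ otherwise. Let $W_i$ index its nonzero columns. Let $F_i'=\proc{LearnBlock}(B_iQ_i,d_i)$, run on the columns in $W_i$.
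\item For $\lambda\in\mathcal S$, let $F_{i,\lambda}=F_i$ if $d_i<\lambda$, and $F_{i,\lambda}=F_i(I-Q_i)+F_i'$ otherwise. Define $\hat B_\lambda$ by
\[
 f^\top\hat B_\lambda x=\sum_if_{U_i}^\top F_{i,\lambda}x+\sum_ix_{U_i}^\top F_if^{>i}.
\]
\end{enumerate}
\end{algo}

\subsection{Learning a Block from Random Witnesses}

\begin{algo}[$\proc{LearnBlock}(B,d)$, for $d\ge\tau$]\leavevmode
\begin{enumerate}
\item View the rectangular matrix $B$ as a bipartite graph $A$ on $m\le2n$ vertices. Measure $\deg_A$ at scale $\tau$, obtaining $\tilde d$, and put $\rho_u=d+\max\{\tilde d_u,0\}$. Let $\eta=\sqrt{\tau/d}$ and $T=\lceil\Lambda/\eta^2\rceil$. Let $h_1$ be the complete bipartite graph with all weights $d/m$.
\item For $t=1,\dots,T$:
\begin{enumerate}
\item Put $D_t=(A-h_t)/(\eta d)$. Release $z^+=\proc{Witness}(D_t)$ and $z^-=\proc{Witness}(-D_t)$.
\item Put $Z_{uv}=z_u^+z_v^+-z_u^-z_v^-$, and let $\bar Z_{uv}$ be $Z_{uv}$ clipped to $[-\frac1{2\eta},\frac1{2\eta}]$. Multiply the weight of each edge $uv$ of $h_t$ by $1+\eta\bar Z_{uv}$.
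\item \emph{Flag} each vertex $u$ whose degree now exceeds $8\rho_u$. Halve the weight of each edge with a flagged endpoint. The result is $h_{t+1}$.
\end{enumerate}
\item Return the biadjacency matrix $\hat B$ of $\frac1T\sum_{t\le T}h_t$.
\end{enumerate}
\end{algo}

It remains to define the witness. For a symmetric $m\times m$ matrix $M$ write $R=M^{-1}$, and let
\[
 \cK=\{M\succ0:R_{uu}<1\text{ for all }u\},\qquad
 \Psi(M)=\begin{cases}\prod_u(1-R_{uu})^4&\text{if }M\in\cK,\\0&\text{otherwise.}\end{cases}
\]
Each $R_{uu}$ is a convex function of $M\succ0$, so $\Psi$ is log-concave.

Let $\varphi(t)=\frac12\operatorname{sech}(\pi t/2)$ be the hyperbolic secant density. It has mean $0$, variance $1$, and moment generating function $1/\cos t\le e^{t^2}$ for $|t|\le1$. Also $|(\log\varphi)'|\le2$ and $-3\le(\log\varphi)''\le0$.

\begin{algo}[$\proc{Witness}(D)$, for symmetric $D$ with zero diagonal]\leavevmode
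\begin{enumerate}
\item Draw $y\in\R^m$ with density proportional to $e^{-\sum_uy_u}\Psi(M)$, where $M=\diag(y)-D$.
\item Draw $g_1,\dots,g_m$ independently from $\varphi$, and release only $z=M^{-1}g$.
\end{enumerate}
\end{algo}

\subsection{Pre- and Post-Processing}\label{sec:wrap}

Let $C_2\ge1$ be the constant of Lemma~\ref{lem:cost}, and set
\[
 b=\min\{\Lambda,\log(e+\eps/\delta)\},\qquad
 \tau=\frac{18C_2\sqrt{b\Lambda}}{\eps}=\Theta(\tau_*),\qquad
 \omega=\frac{6\Lambda}\eps\le\sqrt\Lambda\,\tau .
\]
On the input weights $w$, the complete mechanism does the following.
\begin{enumerate}
\item Release $w^0_e=(w_e+\mathrm{Lap}(3/\eps)-\omega/2)_+$ for every pair $e$. Let $w'$ be $w-w^0$, clipped coordinatewise to $[0,\omega]$.
\item If $b<\Lambda$, let $h=\proc{SpectralRelease}(w')$. If $b=\Lambda$, use instead the smoothed version of this mechanism from Lemma~\ref{lem:convert}(b), with $h=0$ if it outputs $\bot$.
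\item With probability $\beta/4$, replace $h$ by a uniformly random graph whose weights are multiples of $\tau/n$ in $[0,\omega+\tau]$. Output $H=w^0+h$.
\end{enumerate}
The last step absorbs the error of approximate sampling, as in~\cite{BV19}. Until Section~\ref{sec:final} we assume that all sampling is exact.

\section{Privacy Analysis}\label{sec:privacy}

We first define a notion of cost that composes in $\ell_2$ and implies both pure and approximate privacy. We then bound the cost of a witness, and finally that of Algorithm~\ref{alg:main}.

\subsection{Charges and Their Composition}

Consider a mechanism whose input $w$ ranges over a linear subspace of some $\R^N$. Its \emph{transcript} $o$ consists of everything it releases. We assume that $o$ has a positive density $p_w(o)$ with respect to a fixed measure, continuously differentiable in $w$. Write $\partial_a$ for the derivative in direction $a$.

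\begin{definition}
A \emph{charge} is a function $\chi(o,a)=\chi(o,-a)\ge0$, not depending on $w$, such that for all $o,w,a$,
\begin{equation}\label{eq:charge}
 \log p_{w+a}(o)\ge\log p_w(o)+\partial_a\log p_w(o)-\chi(o,a).
\end{equation}
The mechanism has \emph{cost} $\nu$ if it has an efficiently computable charge with
\[
 \E_w\,e^{\chi(o,a)}\le\exp(\Lambda\nu^2\norm a_1^2)\qquad\text{for all }w\text{ and all }a\text{ with }\nu\norm a_1\le1.
\]
\end{definition}

For example, a measurement at scale $\tau$ satisfies~\eqref{eq:charge} with $\chi=32\Lambda\norm a_1^2/\tau^2$, so it has cost $6/\tau$. A step that does not read the input, such as drawing the labels in Lemma~\ref{lem:coarsen}, has charge zero.

\begin{lemma}[Composition]\label{lem:compose}
Suppose a mechanism makes a bounded number of calls to subroutines. The $t$th call has charge $\chi_t$ and input $\Theta_tw+\theta_t$, where the subroutine, the linear map $\Theta_t$ and the vector $\theta_t$ are determined by the earlier transcript.
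\begin{enumerate}
\item[(a)] The function $\chi(o,a)=\sum_t\chi_t(o_t,\Theta_ta)$ is a charge. If $\E[e^{\chi_t}\mid o_{<t}]\le e^{c_t}$, where $c_t$ depends on $o_{<t}$ and always $\sum_tc_t\le c$, then $\E e^\chi\le e^c$.
\item[(b)] If the $t$th call has cost $\nu_t$ and always $\sum_t\nu_t^2\norm{\Theta_ta}_1^2\le\nu^2\norm a_1^2$, then the mechanism has cost $\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a fixed transcript, $\log p_w(o)$ is the sum of the conditional log-densities, so~\eqref{eq:charge} adds up. The process $\exp\sum_{t'\le t}(\chi_{t'}-c_{t'})$ is a supermartingale. This proves (a). For (b), note that $\nu\norm a_1\le1$ implies $\nu_t\norm{\Theta_ta}_1\le1$ for every $t$.
\end{proof}

\begin{lemma}[From cost to privacy]\label{lem:convert}
Let $\mathcal M$ be a mechanism on $\R^N$ with cost $\nu$.
\begin{enumerate}
\item[(a)] If $1\le b\le\Lambda$ and $\eps'=3\nu\sqrt{b\Lambda}\le1$, then $\mathcal M$ is $(\eps',2\eps'e^{-b})$-DP.
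\item[(b)] Draw $\zeta\in\mathbb Z^N$ with independent coordinates, $\Pr[\zeta_i=k]\propto e^{-\Lambda|k|}$, and run $\mathcal M$ on $w+\zeta/\nu$. Output $\bot$ if $\chi(o,e_i/\nu)>3\Lambda$ for some $i$. Independently, also output $\bot$ with probability $e^{-\Lambda}$. Otherwise output $o$. This \emph{smoothed version} is $(6\nu\Lambda,0)$-DP, and it agrees with $\mathcal M(w)$ except with probability $4Ne^{-\Lambda}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the inequality $x\le c+e^{x-c}$ repeatedly. Applying it to $x=\partial_a\log p_w-\chi$ and using~\eqref{eq:charge} gives, for every $c\ge0$,
\begin{equation}\label{eq:slope}
 \partial_ap_w(o)\le(\chi(o,a)+c)\,p_w(o)+e^{-c}p_{w+a}(o).
\end{equation}
The right side is nonnegative, so we may integrate this bound along a segment of inputs and then over an event. Derivatives of probabilities below are understood in this integrated sense.

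(a) Let $\norm a_1\le1$ and $s=\sqrt{b/\Lambda}/\nu$. Then $\chi=\chi(o,sa)$ satisfies $\E e^{\chi}\le e^b$. Fix an event $O$ and let $\pi(w)=\Pr_w[O]$. We have $\E[\chi\mathbf 1_O]\le2b\pi+e^{-b}$. So~\eqref{eq:slope}, with direction $sa$ and $c=b$, gives $s\,\partial_a\pi\le3b\pi+2e^{-b}$. As $\eps'=3b/s$, this implies $\partial_a\pi\le\eps'(\pi+e^{-b})$. By Gr\"onwall's inequality, $\pi(w+a)\le e^{\eps'}\pi(w)+(e^{\eps'}-1)e^{-b}$.

(b) Let $\chi_i=\chi(o,e_i/\nu)$, and let $\mathcal B$ be the set of transcripts with $\max_i\chi_i>3\Lambda$. Since $\E e^{\chi_i}\le e^\Lambda$, we have $\Pr_w[\mathcal B]\le Ne^{-2\Lambda}$ for every $w$. Also $\Pr[\zeta\ne0]\le2Ne^{-\Lambda}$. This proves the last claim.

For an event $O$, let $\pi_O(w)=\E_\zeta\Pr_{w+\zeta/\nu}[O]$. Shifting $\zeta_i$ by one shows that $\pi_O(w\pm e_i/\nu)\le e^\Lambda\pi_O(w)$. Apply~\eqref{eq:slope} with $a=\pm e_i/\nu$ and $c=\Lambda$, and average over $\zeta$. This gives
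\[
 |\partial_i\pi_O|\le\nu\bigl((\Lambda+1)\pi_O+\E[\chi_i\mathbf 1_O]\bigr).
\]
If $O\cap\mathcal B=\emptyset$, then $|\partial_i\pi_O|\le\nu(4\Lambda+1)\pi_O$. For $O=\mathcal B$ we use $\E[\chi_i\mathbf 1_{\mathcal B}]\le3\Lambda\pi_{\mathcal B}+e^{-2\Lambda}$. The probability of $\bot$ is $\pi_\bot=e^{-\Lambda}+(1-e^{-\Lambda})\pi_{\mathcal B}$, and so $|\partial_i\pi_\bot|\le\nu(4\Lambda+2)\pi_\bot$. Hence the probability $\pi$ of any output event satisfies $|\partial_i\pi|\le6\nu\Lambda\,\pi$. Changing one coordinate at a time completes the proof.
\end{proof}

\subsection{Stability of the Witness}

In this subsection $\partial_u$ denotes the derivative in $y_u$, so that $\partial_uR_{vv'}=-R_{vu}R_{uv'}$. On $\cK$ we have $|R_{uv}|\le1$ and $y_u\ge1/R_{uu}>1$. Define
\[
 \Gamma_u=\partial_u\log\Psi=\sum_v\frac{4R_{uv}^2}{1-R_{vv}} .
\]
On the closure of $\cK$ we have $\tr R\le m$. So $R$ is smooth near that closure, and there $\Psi=\prod_u(1-R_{uu})_+^4$. Thus $\Psi$ is $C^2$ and $\Gamma_u\Psi$ is $C^1$ on all symmetric matrices, with bounded derivatives. We may therefore differentiate under the integrals below and integrate by parts without boundary terms. In particular, for smooth $f$ of polynomial growth,
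\begin{equation}\label{eq:ibp}
 \E[\Gamma_uf]=\E[f-\partial_uf].
\end{equation}

\begin{lemma}[Tails]\label{lem:tails}
For every $D$ and $u$, the output of $\proc{Witness}(D)$ satisfies $\E e^{|z_u|}\le4$.
\end{lemma}
\begin{proof}
Let $X=(R^2)_{uu}=\sum_vR_{uv}^2\le m$. Then $\Gamma_u\ge4X$ and $-\partial_uX=2R_{uu}X\le2X$. Taking $f=e^X$ in~\eqref{eq:ibp} gives
\[
 2\E[Xe^X]\le\E e^X\le1+\E[Xe^X].
\]
Hence $\E[Xe^X]\le1$ and $\E e^X\le2$. Since $z_u=\sum_vR_{uv}g_v$ with $|R_{uv}|\le1$, we get $\E e^{\pm z_u}\le\E e^X\le2$.
\end{proof}

\begin{lemma}[Stability]\label{lem:stable}
For symmetric $\Xi$ with zero diagonal, let $r=\sum_{u,v}|\Xi_{uv}|(1+|z_u|)$. Then $\chi(z,\Xi)=C\min\{r,r^2\}$ is a charge for \proc{Witness}. Moreover, $\E e^\chi\le\exp(C'\norm\Xi_1^2)$ for every $D$ whenever $\norm\Xi_1\le1/C'$.
\end{lemma}
\begin{proof}
By the change of variables $g=Mz$, the density of $z$ is $p_D(z)=\mathcal I(D)/\mathcal I_0(D)$, where
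\[
 \mathcal I_0=\int e^{-\tr M}\Psi(M)\,dy,\qquad
 \mathcal I=\int\Phi(M)\,dy,\qquad
 \Phi(M)=e^{-\tr M}\Psi(M)\det M\prod_u\varphi((Mz)_u).
\]
Fix $z$ and put $l_u=1+|z_u|$. Let $\E'$ denote expectation over $y$ with density proportional to $\Phi$.

\smallskip\noindent\emph{Diagonal directions.}
We have $\partial_u\log\Phi=\Gamma_u+\theta_u$, where $\theta_u=-1+R_{uu}+z_u(\log\varphi)'((Mz)_u)$ satisfies $|\theta_u|\le2l_u$. Since $\int\partial_u\Phi=0$, it follows that $\E'\Gamma_u\le2l_u$. Next,
\[
 -\partial_u\Gamma_u=2R_{uu}\Gamma_u+\sum_v\frac{4R_{uv}^4}{(1-R_{vv})^2}\le2\Gamma_u+\frac{\Gamma_u^2}4 .
\]
The identity $\int\partial_u(\Gamma_u\Phi)=0$ reads $\E'[\partial_u\Gamma_u+\Gamma_u^2+\theta_u\Gamma_u]=0$. So $\frac34\E'\Gamma_u^2\le(2+2l_u)\E'\Gamma_u$, and
\begin{equation}\label{eq:gamma}
 \E'\Gamma_u\le2l_u,\qquad\E'\Gamma_u^2\le11\,l_u^2 .
\end{equation}

\smallskip\noindent\emph{One pair.}
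Let $\Xi=e_ue_{u'}^\top+e_{u'}e_u^\top$, and let dots denote derivatives along $D+t\Xi$. Then $\dot R=R\Xi R$ and $\ddot R=2R\Xi R\Xi R$. Hence
\[
 |\dot R_{vv}|\le R_{uv}^2+R_{u'v}^2,\qquad 0\le\ddot R_{vv}\le4(R_{uv}^2+R_{u'v}^2).
\]
Write $\Gamma=\Gamma_u+\Gamma_{u'}$. These bounds show that the first derivative of $\log\Psi$ is at most $\Gamma$ in absolute value, and that its second derivative is at least $-4\Gamma-\Gamma^2/4$. The first two derivatives of $\log\det M$ are $-2R_{uu'}$ and $-\tr(R\Xi R\Xi)$, which are bounded by $2$ and $4$. Only the coordinates $u,u'$ of $Mz$ change. So the first two derivatives of $\sum_v\log\varphi((Mz)_v)$ are bounded by $2(l_u+l_{u'})$ and $3(l_u^2+l_{u'}^2)$. With~\eqref{eq:gamma}, we obtain
\begin{equation}\label{eq:pair}
 \E'|\partial_\Xi\log\Phi|\le Cr,\qquad-\E'\partial_\Xi^2\log\Phi\le Cr^2,
\end{equation}
where $r=l_u+l_{u'}$ for this $\Xi$. Also $|\partial_\Xi\log\mathcal I_0|\le\E\Gamma=2$, by~\eqref{eq:ibp} with $f=1$.

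\smallskip\noindent\emph{General directions.}
The function $\log\Phi$ is concave, so $\Xi\mapsto(-\E'\partial_\Xi^2\log\Phi)^{1/2}$ is a seminorm. By the triangle inequality, \eqref{eq:pair} and $|\partial_\Xi\log\mathcal I_0|\le r$ hold for every $\Xi$. Now
\[
 \partial_\Xi\log\mathcal I=\E'\partial_\Xi\log\Phi,\qquad
 \partial_\Xi^2\log\mathcal I=\E'\partial_\Xi^2\log\Phi+\operatorname{Var}'(\partial_\Xi\log\Phi),
\]
and $\log\mathcal I_0$ is concave by (F1). So $F(t)=\log p_{D+t\Xi}(z)$ satisfies $|F'|\le Cr$ and $F''\ge-Cr^2$ for all $t$. Therefore $F(1)\ge F(0)+F'(0)-C\min\{r,r^2\}$, which is~\eqref{eq:charge}.

Finally, $r=\norm\Xi_1\bar l$, where $\bar l$ is a convex combination of the $l_u$ with weights independent of $z$. Lemma~\ref{lem:tails} and Jensen's inequality give $\E e^{\bar l}\le4e$. If $C\norm\Xi_1\le1/2$, then $e^\chi\le1+\chi e^\chi\le1+C\norm\Xi_1^2\,\bar l^{\,2}e^{\bar l/2}$. Taking expectations finishes the proof.
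\end{proof}

\subsection{The Total Cost}

\begin{lemma}\label{lem:cost}
\proc{SpectralRelease} has cost $C_2/\tau$ for an absolute constant $C_2$.
\end{lemma}
\begin{proof}
Given the earlier transcript, the input of every measurement and every witness is an affine function of the original input. So Lemma~\ref{lem:compose} applies throughout.

In \proc{LearnBlock}, a change $a$ of the input changes each $D_t$ by $2\norm a_1/(\eta d)$ in $\ell_1$. We have $T\le2\Lambda/\eta^2$, $\eta^2d=\tau$ and $\eta d\ge\tau$. By Lemmas~\ref{lem:stable} and~\ref{lem:compose}(a), for $\norm a_1\le\tau/C$ the $2T$ witnesses satisfy
\[
 \E e^\chi\le\exp\bigl(CT\norm a_1^2/(\eta d)^2\bigr)\le\exp\bigl(2C\Lambda\norm a_1^2/\tau^2\bigr).
\]
Thus \proc{LearnBlock} has cost $O(1/\tau)$, whatever $d$ is.

In \proc{Cross}, the blocks $B_i$ contain disjoint entries of $B$, so their changes $a_i$ satisfy $\sum_i\norm{a_i}_1^2\le\norm a_1^2$. Multiplication by $Q_i$ does not increase the $\ell_1$ norm. So \proc{Cross} has cost $O(1/\tau)$, and steps 1--3 of \proc{Refine} have cost at most $C_3/\tau$ for some constant $C_3$.

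We show by induction that \proc{Refine} has cost $2C_3/\tau$. The map $B\mapsto\Pi_k^\top B\Pi_k$ does not increase the $\ell_1$ norm. Writing $s_\lambda$ for the branching factor at $\lambda$, the squared cost is at most
\[
 \frac{C_3^2}{\tau^2}+\sum_{\lambda\in\mathcal S}s_\lambda\cdot\frac{4C_3^2}{s_\lambda^{3/2}\tau^2}\le\frac{4C_3^2}{\tau^2}.
\]
The last step uses $\sum_\lambda s_\lambda^{-1/2}\le\sum_{r\ge0}\lfloor(2^rK_0)^{1/20}\rfloor^{-1/2}\le1/2$.

Finally, the calls in step 2 of Algorithm~\ref{alg:main} have costs $2C_3/(2^r\tau)$, whose squares form a geometric series.
\end{proof}

\section{Utility Analysis}\label{sec:utility}

We work upward from the witness. A run is \emph{good} if every measurement at a scale $\tau$ is correct to within $\tau/4$, and if the martingale bound~\eqref{eq:freedman} below holds in every call of \proc{LearnBlock} whose input satisfies the hypothesis of Lemma~\ref{lem:learn}. A run involves at most $n^{O(1)}(r_*+1)$ such events. Each fails with conditional probability at most $e^{-\Lambda}$, and $r_*=O(\log(n\Lambda))$. So a run is good with probability at least $1-\beta/4$.

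\subsection{The Witness Certificate}

\begin{lemma}\label{lem:cert}
Let $z=\proc{Witness}(D)$ and $\alpha_u=\E[z_u(Dz)_u]$. Then $\alpha_u\ge-1$ for all $u$, and $D\preceq\diag(12+11\alpha_u)_u$.
\end{lemma}
\begin{proof}
Fix $u$ and put $f_v=y_uR_{uv}^2\ge0$. Since $-\partial_vf_v\le2R_{vv}f_v\le2f_v$, identity~\eqref{eq:ibp} gives $\E[\Gamma_vf_v]\le3\E f_v$. Also
\[
 \frac4{1-R_{vv}}=4(1+R_{vv})+\frac{4R_{vv}^2}{1-R_{vv}}\le8+\Gamma_v .
\]
Applying~\eqref{eq:ibp} with $f=y_u$, we get
\[
 \E y_u-1=\E[y_u\Gamma_u]=\sum_v\E\Bigl[\frac{4f_v}{1-R_{vv}}\Bigr]\le11\,\E[y_u(R^2)_{uu}].
\]
On the other hand, $(Dz)_u=y_uz_u-g_u$, and $g$ is independent of $y$ with identity covariance. So
\[
 \alpha_u=\E[y_u(R^2)_{uu}]-\E R_{uu}\ge\frac{\E y_u-1}{11}-1 .
\]
Both claims follow, because $y_u>1$ and $D\preceq\diag(y)$ hold surely.
\end{proof}

\subsection{Multiplicative-Weight Updates}

\begin{lemma}\label{lem:learn}
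Let $B$ be entrywise nonnegative, with row sums at most $2d$ and column sums $c(v)$. In a good run, $\hat B=\proc{LearnBlock}(B,d)$ satisfies
\[
 \norm{(B-\hat B)x}^2\le C\tau\sum_v(c(v)+d)\,x_v^2\qquad\text{for all }x.
\]
\end{lemma}
\begin{proof}
We have $\max\{\deg_A(u),d\}\le\rho_u\le\deg_A(u)+2d$. In particular $\rho_u\le4d$ for every row $u$. The update multiplies weights by at most $3/2$, so flagging maintains $\deg_{h_t}(u)\le8\rho_u$. Hence every weight of $h_t$ is at most $32d$.

Let $\E_t$ denote expectation given the history before round $t$, and put
\[
 \alpha_{t,u}=\sum_v(A-h_t)_{uv}\,\E_tZ_{uv}.
\]
This is $\eta d$ times the sum of the two values $\alpha_u$ that Lemma~\ref{lem:cert} assigns to $D_t$ and $-D_t$. Therefore
\begin{equation}\label{eq:round}
 \alpha_{t,u}\ge-2\eta d,\qquad\pm(A-h_t)\preceq\diag(23\eta d+11\alpha_{t,u})_u .
\end{equation}

Let $N_u$ be the number of rounds in which $u$ is flagged, and let $N_*=\max_uN_u$. Each edge starts at $d/m$, ends at no more than $32d$, and is halved at most $2N_*$ times. Since $\log(1+x)\ge x-x^2$ for $|x|\le1/2$,
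\[
 \sum_t(\eta\bar Z_{uv}-\eta^2\bar Z_{uv}^2)\le\log(32m)+2N_* .
\]
Each flag removes at least $4\rho_u$ from the degree of $u$. This degree starts at no more than $\rho_u$ and stays nonnegative, so
\[
 -\eta\sum_t\sum_v(h_t)_{uv}\bar Z_{uv}\le\rho_u-4\rho_uN_u .
\]
Multiply the first inequality by $A_{uv}$, sum over $v$, and add the second. With
\[
 X_{t,u}=\frac1{\rho_u}\sum_v\Bigl(\eta(A-h_t)_{uv}\bar Z_{uv}-\eta^2A_{uv}\bar Z_{uv}^2\Bigr),
\]
we obtain $\sum_tX_{t,u}\le\log(32m)+1+2N_*-4N_u$.

Lemma~\ref{lem:tails} gives $\E_tZ_{uv}^2\le C$, and clipping changes $Z_{uv}$ by at most $2\eta Z_{uv}^2$. Also $\sum_v(A+h_t)_{uv}\le9\rho_u$. Hence
\[
 |X_{t,u}|\le5,\qquad\E_tX_{t,u}^2\le C\eta^2,\qquad\E_tX_{t,u}\ge\eta\alpha_{t,u}/\rho_u-C\eta^2 .
\]
Since $\eta^2T\le2\Lambda$, fact (F2) shows that, except with probability $e^{-\Lambda}$,
\begin{equation}\label{eq:freedman}
 \sum_t(\E_tX_{t,u}-X_{t,u})\le C\Lambda .
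\end{equation}
In a good run we therefore have, for every $u$,
\[
 \frac\eta{\rho_u}\sum_t\alpha_{t,u}\le C\Lambda+2N_*-4N_u .
\]
By~\eqref{eq:round} the left side is at least $-4\Lambda$. Choosing $u$ with $N_u=N_*$ shows that $N_*\le C\Lambda$. Consequently $\frac1T\sum_t\alpha_{t,u}\le C\eta\rho_u$ for every $u$.

Averaging~\eqref{eq:round} over $t$ gives $\pm(A-\frac1T\sum_th_t)\preceq C\eta\diag(\rho)$. Thus $|f^\top(B-\hat B)x|\le C\eta\norm f_\rho\norm x_\rho$ for all $f,x$. The lemma follows from $\norm f_\rho^2\le4d\norm f^2$ and $\eta^2d=\tau$.
\end{proof}

\subsection{The Cross Terms}

For a fixed $\lambda\in\mathcal S$, write
\[
 \cE(x)=x^\top(L_B+L_q+\lambda I)x,\qquad\norm f_{\Delta+\lambda}^2=\norm f_\Delta^2+\lambda\norm f^2 .
\]

\begin{lemma}\label{lem:cross}
Let $B$ be entrywise nonnegative with $\deg_B\le\Delta$. In a good run, for every $\lambda\in\mathcal S$ and all $f,x$,
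\[
 |f^\top(B-\hat B_\lambda)x|\le C\sqrt{\tau/\lambda}\;\norm f_{\Delta+\lambda}\sqrt{\cE(x)} .
\]
\end{lemma}
\begin{proof}
The rows of $B_i$ and of $B_iQ_i$ sum to at most $2d_i$, so Lemma~\ref{lem:learn} applies to both. Let $E_i'=\sum_{u\in U_i}\sum_vB_{uv}(x_u-x_v)^2$, so that $\sum_iE_i'\le2\cE(x)$. From $x_v^2\le2(x_u-x_v)^2+2x_u^2$ we get
\begin{equation}\label{eq:col}
 \sum_vc_i(v)x_v^2\le2E_i'+4d_i\norm{x_{U_i}}^2 .
\end{equation}
We split the error in~\eqref{eq:split} into three parts.

\smallskip\noindent\emph{The second sum.}
For $v\in U_j$ we have $\sum_{i<j}(c_i(v)+d_i)\le2\Delta_v$. So $\sum_i\norm{(B_i-F_i)f^{>i}}^2\le C\tau\norm f_\Delta^2$. By Cauchy--Schwarz this part is at most $C\sqrt\tau\norm f_\Delta\norm x$, and $\norm x^2\le\cE(x)/\lambda$.

\smallskip\noindent\emph{The first sum, over $d_i<\lambda$.}
These $d_i$ add up to at most $2\lambda$. With~\eqref{eq:col} this gives $\sum_i\norm{(B_i-F_i)x}^2\le C\tau\cE(x)$. So this part is at most $C\sqrt\tau\norm f\sqrt{\cE(x)}$, and $\norm f^2\le\norm f_{\Delta+\lambda}^2/\lambda$.

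\smallskip\noindent\emph{The first sum, over $d_i\ge\lambda$.}
Since $\sum_id_i\norm{f_{U_i}}^2\le\norm f_\Delta^2$, it suffices to prove
\begin{equation}\label{eq:high}
 \sum_{i:d_i\ge\lambda}\frac{\norm{(B_i-F_{i,\lambda})x}^2}{d_i}\le\frac{C\tau\,\cE(x)}\lambda .
\end{equation}
Let $M_i=\sum_{v,v'}Q_i(v,v')(x_v-x_{v'})^2$, to which only moved vertices $v$ contribute. By~\eqref{eq:move},
\[
 M_i\le64\sum_{j\ge i}(j-i+2)^2E_j(x)/d_j\le C\cE(x)/d_i .
\]
A moved vertex has $c_i(v)\le3d_i$. A vertex that is neither moved nor exceptional has $c_i(v)\ge d_i$.

We have $B_i-F_{i,\lambda}=(B_i-F_i)(I-Q_i)+(B_iQ_i-F_i')$. The vector $x-Q_ix$ is supported on moved vertices and has squared norm at most $M_i$. Lemma~\ref{lem:learn} gives
\begin{align*}
 \norm{(B_i-F_i)(x-Q_ix)}^2&\le C\tau d_iM_i,\\
 \norm{(B_iQ_i-F_i')x}^2&\le C\tau\Bigl(\sum_{v,v'}c_i(v)Q_i(v,v')x_{v'}^2+d_i\norm{x_{W_i}}^2\Bigr).
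\end{align*}
The double sum is at most $2\sum_vc_i(v)x_v^2+6d_iM_i$. Each vertex of $W_i\cap U_j$ has $c_i(v)\ge d_i$, is exceptional, or has its label in $J_{j-i}$. So the $i$th term of~\eqref{eq:high} is at most $C\tau$ times
\[
 M_i+\frac1{d_i}\sum_vc_i(v)x_v^2+\sum_{j\ge i}\ \sum_{v\in U_j,\ \ell(v)\in J_{j-i}}x_v^2+\sum_{j\ge i}\norm{x_{X_j}}^2 .
\]
Now sum over $i$ with $d_i\ge\lambda$. The first two terms contribute $O(\cE(x)/\lambda)$, by the bound on $M_i$ and by~\eqref{eq:col}. The third contributes at most $\norm x^2$, because the intervals $J_k$ are disjoint. In the fourth, each $X_j$ occurs at most $\min\{j+1,2d_j/\lambda\}$ times. By~\eqref{eq:exc} it contributes at most
\[
 8\sum_j\bigl((j+1)2^{-j/2}\norm x^2+2E_j(x)/\lambda\bigr)=O(\cE(x)/\lambda).
\]
This proves~\eqref{eq:high}.
\end{proof}

\subsection{The Recursion}

\begin{lemma}\label{lem:refine}
There is an absolute constant $C_1$ such that, in a good run, every call of \proc{Refine} with $A$ entrywise nonnegative and $L_A\preceq P$ satisfies~\eqref{eq:refine} for all $\lambda\in\mathcal S$.
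\end{lemma}
\begin{proof}
We argue by induction on the recursion tree. In a good run, $0\le Y\le A$ and $A-Y\le\tau/2$ entrywise. If $\lambda\ge n^2\tau$, the error has norm at most $n\tau\le\sqrt{\tau\lambda}$, and we are done. So assume $\lambda<n^2\tau$.

We have $L_B\preceq L_A\preceq P$. Hence every graph $q$ with $B_{uv}\le q_{uv}\le B_{uv}+\tau/(2n)$ is feasible in step 2, and the search succeeds. It follows that $\deg_B\le\Delta$ and $\cE(x)\le2x^\top(P+\lambda I)x$.

\smallskip\noindent\emph{The recursive calls are valid.}
Each $A_k$ is entrywise nonnegative. For all $\xi$ and $x$,
\[
 \xi^\top L_{A_k}\xi=\frac12\sum_{u,u',v,v'}B_{uu'}\Pi_k(u,v)\Pi_k(u',v')(\xi_v-\xi_{v'})^2\le3x^\top L_Bx+3\cV_k(x,\xi).
\]
Here we wrote $\xi_v-\xi_{v'}=(\xi_v-x_u)+(x_u-x_{u'})+(x_{u'}-\xi_{v'})$. Hence $L_{A_k}\preceq P_k'$.

\smallskip\noindent\emph{Three estimates.}
Fix $x$ and put $f_k=x-\Pi_kx$. We claim that
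\begin{equation}\label{eq:three}
 \frac1s\sum_k\cV_k(x,x_{V_k})\le C\cE(x),\qquad
 \lambda\sum_k\norm{x_{V_k}}^2\le C\cE(x),\qquad
 \frac1s\sum_k\norm{f_k}_{\Delta+\lambda}^2\le C\cE(x).
\end{equation}
For $d_j\ge\lambda$ we have $1/s\ge2^{-j/20}$. The first estimate is then~\eqref{eq:move} for the $s$ intervals of step 4(a), multiplied by $2d_j$ and summed over $j$.

For the second, a vertex lies in at most one $V_k$ unless it belongs to some $X_j$ with $d_j\ge s\lambda$. By~\eqref{eq:exc} and $s\tau\le\lambda$, these exceptional vertices contribute at most
\[
 8s\lambda\sum_{j:d_j\ge s\lambda}\Bigl(\sqrt{\tau/d_j}\,\norm x^2+E_j(x)/d_j\Bigr)\le C\cE(x).
\]

For the third, the nonzero rows of $\Pi_k$ have $\Delta_u\ge\lambda$. By Jensen's inequality they contribute at most $2\cV_k(x,x_{V_k})$. The zero rows with $d_j<\lambda$ contribute at most $3\lambda\norm x^2$. The remaining zero rows lie in sets $X_j$ with $\lambda\le d_j<s\lambda$. By~\eqref{eq:exc} they contribute at most
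\[
 24\sum_{j:\lambda\le d_j<s\lambda}\bigl(\sqrt{\tau d_j}\,\norm x^2+E_j(x)\bigr)\le C\cE(x).
\]

\smallskip\noindent\emph{The error.}
The matrix $A-Y-B$ is diagonal with entries in $[0,\tau]$. Since $B$ is symmetric, $x^\top Bx=f_k^\top B(2x-f_k)+x_{V_k}^\top A_kx_{V_k}$ for every $k$. Therefore
\[
 |x^\top(A-\hat A_\lambda)x|\le\tau\norm x^2+\frac1s\sum_k|f_k^\top(B-\hat B_\lambda)(2x-f_k)|+\frac1s\sum_k|x_{V_k}^\top(A_k-\hat A^{(k)})x_{V_k}| .
\]
We have $\cE(2x-f_k)\le8\cE(x)+8\norm{f_k}_{\Delta+\lambda}^2$. By Lemma~\ref{lem:cross} and~\eqref{eq:three}, the first two terms total at most $C\sqrt{\tau/\lambda}\,x^\top(P+\lambda I)x$. By the induction hypothesis, the definition of $P_k'$ and~\eqref{eq:three}, the last term is at most
\begin{multline*}
 C_1\sqrt{\frac{s^{3/4}\tau}{s\lambda}}\cdot\frac1s\sum_k\Bigl(3x^\top Px+3\cV_k(x,x_{V_k})+s\lambda\norm{x_{V_k}}^2\Bigr)\\
 \le C's^{-1/8}\,C_1\sqrt{\tau/\lambda}\;x^\top(P+\lambda I)x .
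\end{multline*}
The constants $C,C'$ depend on neither $C_1$ nor $K_0$. For large $K_0$ we have $C's^{-1/8}\le1/2$, and $C_1=\max\{1,2C\}$ closes the induction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:final}

\paragraph{Accuracy.}
Except with probability $n^2e^{-\Lambda}$, all Laplace variables in Section~\ref{sec:wrap} have absolute value at most $\omega/2$. Then $0\le w^0\le w$ and $w=w^0+w'$. So $L_H-L_G=L_h-L$, where $L=L_{w'}\preceq L_G$. Consider a good run of \proc{SpectralRelease} on $w'$.

We claim that $L\preceq P_r\preceq2L+\lambda_rI$ for all $r$. This holds for $r=r_*$, since $L\preceq n\omega I$. Suppose it holds for $r+1$. By Lemma~\ref{lem:refine} and the choice of $K_1$, the estimate in step 2 satisfies
\[
 \pm(\diag(\tilde d)-\hat A-L)\preceq\tfrac16(P_{r+1}+\lambda_rI).
\]
Hence $L\preceq P_r\preceq L+\frac13(2L+3\lambda_rI)$, which proves the claim.

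In step 3 we thus get $\pm(\hat L_r-L)\preceq(C_1+1)\sqrt{\tau/\lambda_r}\,(P_0+\lambda_rI)$ for all $r$. So every graph between $w'$ and $w'+\tau/n$ is feasible in step 4, and the search succeeds. Rounding changes the Laplacian by at most $\tau$ in norm.

Given $x\ne0$, take the least $r$ with $\lambda_r\norm x^2\ge x^\top Lx$. Then $x^\top(P_0+\lambda_rI)x\le4\lambda_r\norm x^2$ and $\lambda_r\norm x^2\le2x^\top Lx+K_1\tau\norm x^2$. Therefore
\[
 |x^\top(L_h-L)x|\le C\sqrt{\tau\lambda_r}\,\norm x^2\le C'\Bigl(\sqrt{\tau\cdot x^\top L_Gx}\;\norm x+\tau\norm x^2\Bigr).
\]
Including the smoothing of Lemma~\ref{lem:convert}(b), the failure probability so far is at most $\beta/2$. The random replacement of $h$ adds $\beta/4$. The sampling error $\mu$ chosen below adds less than $\beta/4$.

\paragraph{Privacy.}
The release of $w^0$ is $(\eps/3,0)$-DP. Given $w^0$, the map $w\mapsto w'$ does not increase $\ell_1$ distances. By Lemmas~\ref{lem:cost} and~\ref{lem:convert} and the choice of $\tau$, step 2 of Section~\ref{sec:wrap} is $(\eps/3,0)$-DP if $b=\Lambda$. Otherwise it is $(\eps/6,\delta/3)$-DP.

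The graph $h$ lies in a set $\mathcal H$ with $\log|\mathcal H|=O(n^2\log(n\Lambda))$. We implement step 2 to within total variation $\mu=\eps\beta/(48|\mathcal H|)$ on every input. After the random replacement, every nonempty event has probability at least $\beta/(4|\mathcal H|)$. So the implementation changes each probability by a factor of at most $e^{\eps/6}$. Steps 2 and 3 together are therefore $(2\eps/3,\delta)$-DP, and the whole mechanism is $(\eps,\delta)$-DP.

\paragraph{Running time.}
Below, ``polynomial'' means polynomial in $n$, $\Lambda$ and $\log(1/\mu)$. There are polynomially many calls, and each \proc{LearnBlock} has $T=O(n\Lambda)$ rounds because $d_i\le n\tau$. The charges needed in Lemma~\ref{lem:convert}(b) are explicit sums over the transcript. By restarts, the constructions of Lemma~\ref{lem:coarsen} all finish in polynomial time except with probability $\mu/3$.

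Except with probability $\mu/3$, all Gaussian and lattice variables are at most a polynomial multiple of their scale. The weights $w'$ are at most $\sqrt\Lambda\,\tau$. Contraction does not increase $\ell_1$ norms, and an entry of $A-Y$ equals either the entry of $A$ or $\tau/4$ minus its noise. So every input $D$ of \proc{Witness} has polynomially bounded $\norm D_1$. If one of these exceptional events occurs, we stop and set $h=0$.

It remains to sample $y$, for which we check the hypotheses of (F5). The unnormalized density is at most $e^{-\sum_uy_u}$ and is supported on $y\ge0$. It is at least $2^{-4m}e^{-\sum_uy_u}$ when every $y_u\ge\norm D_1+2$. Hence its covariance is polynomially bounded. For the same reason, starting from $y_u=\norm D_1+2+\mathrm{Exp}(1)$ gives a density ratio of $e^{O(m(\norm D_1+1))}$.

The argument for~\eqref{eq:gamma}, with $\theta_u=-1$, gives $\E\Gamma_u^2\le11$. So the Fisher information matrix of $y$ has trace $O(m)$. By the Cram\'er--Rao inequality, the covariance is at least $I/(Cm)$. Thus (F5) implements all witnesses in polynomial time with total error $\mu/3$. Since $\log(1/\mu)$ is polynomial in $n$, $\log(1/\eps)$ and $\log(1/\beta)$, the theorem follows.\qed

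\section{AI Disclosure}

This paper, including its proofs, was written by an AI system. The proofs have not been refereed or formally verified.

\appendix
\section{Coarsening a Degree Class}\label{app:coarsen}

We build a two-step random walk on $U_j$ with small transition probabilities. We then choose labels that are evenly spread in each of its rows.

\begin{proof}[Proof of Lemma~\ref{lem:coarsen}]
For $c\in V$ let $\sigma_c=\sum_{u\in U_j}q_{uc}$. Call $c$ \emph{rich} if $\sigma_c\ge2^{j/2}\tau$, and \emph{poor} otherwise. Let $X_j$ consist of the $u\in U_j$ that send weight at least $d_j/4$ to poor vertices. Then
\[
 \frac{d_j}4\norm{x_{X_j}}^2\le\sum_{u\in U_j}\sum_{c\text{ poor}}q_{uc}\bigl(2x_c^2+2(x_u-x_c)^2\bigr)\le2\cdot2^{j/2}\tau\norm x^2+2E_j(x),
\]
which is~\eqref{eq:exc}.

\smallskip\noindent\emph{The walk.}
For $u,v\in U_j$ define
\[
 W_{uv}=\frac1{2d_j}\sum_{c\text{ rich}}\frac{q_{uc}q_{vc}}{\sigma_c}.
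\]
This matrix is symmetric. Its entries are at most $2^{-j/2}$ and its row sums are at most $1$. Every $u\in U_j$ has $\deg_q(u)\ge3d_j/4$, so the rows outside $X_j$ sum to at least $1/4$. From $(x_u-x_v)^2\le2(x_u-x_c)^2+2(x_v-x_c)^2$ we get
\begin{equation}\label{eq:walk}
 \sum_{u,v}W_{uv}(x_u-x_v)^2\le2E_j(x)/d_j .
\end{equation}

\smallskip\noindent\emph{The labels.}
Split each row $u$ into the groups $\mathcal G_{u,a}=\{v:2^{-a-1}<W_{uv}\le2^{-a}\}$, $a\in\mathbb Z$. A nonempty group has $a>j/2-1$. Discard the groups with fewer than $2^{a/2}$ elements. In each row this discards weight at most $\sum_{a>j/2-1}2^{-a/2}\le1/8$.

Draw the labels independently and uniformly, and let $\theta=2^{-j/20}/4$. Call a retained group $\mathcal G$ \emph{bad} if the empirical distribution function of its labels is not uniformly within $\theta$ of the identity. By (F3) this has probability at most $2e^{-2\theta^2|\mathcal G|}$.

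Give $\mathcal G=\mathcal G_{u,a}$ the weight $\omega_{\mathcal G}=\theta^22^{-a}/4$. The groups containing a given $v$ have total weight at most $\frac{\theta^2}2\sum_uW_{uv}\le\theta^2/2$. So the product in (F4) is at least $e^{-\theta^2|\mathcal G|}$, and it suffices to check that $2e^{-\theta^2|\mathcal G|}\le\omega_{\mathcal G}$. Since $j<2a+2$, we have $\theta^2\ge2^{-a/5}/32$. Hence $\theta^2|\mathcal G|\ge2^{3a/10}/32$ and $\omega_{\mathcal G}\ge2^{-6a/5}/128$. The required inequality holds once $K_0$, and with it $a$, is large enough. There are at most $n^2$ groups, so (F4) finds labels with no bad group in expected polynomial time.

\smallskip\noindent\emph{The vectors $Q_u^J$.}
An interval $J$ with $|J|\ge4\theta$ contains the labels of at least a fraction $|J|/2$ of each retained group. These vertices carry at least a fraction $|J|/4$ of the group's weight. So for $u\notin X_j$,
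\[
 \sum_{v:\ell(v)\in J}W_{uv}\ge\frac{|J|}4\Bigl(\frac14-\frac18\Bigr)=\frac{|J|}{32}.
\]
Let $Q_u^J$ be row $u$ of $W$, restricted to these $v$ and normalized. Then $|J|\,Q_u^J(v)\le32W_{uv}\mathbf 1[\ell(v)\in J]$. Summing over disjoint intervals and using~\eqref{eq:walk} gives~\eqref{eq:move}.
\end{proof}

\section{Lower Bound for Every \texorpdfstring{$\delta\le\eps/\log n$}{delta}}\label{app:lower}

We embed many instances of private mean estimation on a hypercube into one bipartite graph. Accurate cuts would solve a typical instance, and the fingerprinting argument of~\cite{SU16,BSU17} shows that this violates privacy.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $a=\lfloor n/2\rfloor$, $k=\lfloor(200\gamma)^{-2}\rfloor\ge1$ and $r=\lfloor\log_2(a/k)\rfloor=\Theta_\kappa(\log n)$. Put
\[
 \omega=\bigl\lfloor10^{-4}\min\{r,\log(\eps/\delta)\}/\eps\bigr\rfloor,\qquad b=\omega\eps,\qquad m=\bigl\lfloor\sqrt{r/b}/20\bigr\rfloor .
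\]
For large $n$ we have $b\ge1$, $b=\Theta(\min\{r,\log(\eps/\delta)\})$ and $m\ge5$.

\smallskip\noindent\emph{The input.}
Take $a$ left vertices and the right vertices $[k]\times\{\pm1\}^r$. Any remaining vertices are isolated. For each left vertex $u$ and each $j\in[k]$, independently draw $\theta^{uj}$ uniformly from $[-1,1]^r$. Then draw $m$ independent samples from the product distribution on $\{\pm1\}^r$ with mean $\theta^{uj}$. Each sample $X$ adds weight $\omega$ to the edge between $u$ and $(j,X)$. Let $\bar X^{uj}$ be the mean of these samples. The total weight is $W=akm\omega$.

Suppose for a contradiction that $\alpha\le W/(200\sqrt k)$.

\smallskip\noindent\emph{Cuts reveal the means.}
For $i\in[r]$, define the $a\times k$ matrix $M^i(G)$ by
\[
 M^i_{uj}(G)=\sum_{z\in\{\pm1\}^r}z_i\,w_G(u,(j,z))=m\omega\bar X_i^{uj},
\]
and define $M^i(H)$ by the same sum for $H$.

For disjoint sets $S,T$, the weight between them is $\frac12(w_G(S)+w_G(T)-w_G(S\cup T))$. These three cuts weigh at most $2W$ in total. So when~\eqref{eq:cut} holds, $H$ preserves the weight between $S$ and $T$ to within $\gamma W+\frac32\alpha$. For sign vectors $x,y$, the value $x^\top M^iy$ is a signed sum of four such weights, so it is preserved to within $4\gamma W+6\alpha$.

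Choose $y$ uniformly and $x$ optimally. The inequalities of Khintchine and Cauchy--Schwarz give
\[
 \norm{M^i(H)-M^i(G)}_1\le\sqrt{2k}\,(4\gamma W+6\alpha)\le0.08\,W .
\]
Let $f_i^{uj}$ be $M^i_{uj}(H)/(m\omega)$, clipped to $[-1,1]$. Allowing for failure with probability $1/40$, the average of $\E|f_i^{uj}-\bar X_i^{uj}|$ over $u,j,i$ is at most $0.08+0.05<1/6$. Fix a pair $(u,j)$ with $\E\norm{f^{uj}-\bar X^{uj}}_1\le r/6$, and drop the superscripts. Denote its samples by $X^1,\dots,X^m$.

\smallskip\noindent\emph{Accuracy forces correlation.}
Differentiating the law of the samples gives
\[
 \E\Bigl[f_i\sum_l(X^l_i-\theta_i)\Bigm|\theta\Bigr]=(1-\theta_i^2)\,\frac{\partial}{\partial\theta_i}\E[f_i\mid\theta].
\]
Integrating by parts in $\theta_i$ and using $\E[\theta_i\bar X_i]=1/3$, we obtain
\begin{equation}\label{eq:finger}
 \sum_{l=1}^m\E\langle f,X^l-\theta\rangle=2\,\E\langle f,\theta\rangle\ge\frac{2r}3-2\,\E\norm{f-\bar X}_1\ge\frac r3 .
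\end{equation}

\smallskip\noindent\emph{Privacy forbids it.}
If sample $l$ is deleted from the input, then $f$ and $X^l$ are independent given $\theta$. Hoeffding's inequality then gives $\Pr[\langle f,X^l-\theta\rangle>t]\le e^{-t^2/(2r)}$. Restoring the sample changes the input by $\omega$. By group privacy, on the true input this probability is at most $e^{b-t^2/(2r)}+\delta e^b/\eps$.

We have $\delta e^b/\eps\le\sqrt{\delta/\eps}\le1/\sqrt{\log n}$, and the inner product is at most $2r$. Integrating the tail from $t=\sqrt{2rb}$ gives
\[
 \E\langle f,X^l-\theta\rangle\le\sqrt{2rb}+\sqrt{\frac r{2b}}+\frac{2r}{\sqrt{\log n}}\le5\sqrt{rb}.
\]
The left side of~\eqref{eq:finger} is therefore at most $5m\sqrt{rb}\le r/4$, a contradiction. Hence
\[
 \alpha>\frac{a\sqrt k\,m\omega}{200}=\Omega\Bigl(\frac{n\sqrt{rb}}{\gamma\eps}\Bigr),
\]
which is the claimed bound.
\end{proof}

\end{document}
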